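# Sub-Riemannian geodesics need not be differentiable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a length-minimizing geodesic in a Carnot group of rank two that has neither a left nor a right derivative at an interior point. This answers the $C^1$ regularity problem for sub-Riemannian geodesics in the negative, already for left-invariant structures. At the singular point the geodesic has a continuum of blow-ups, and only one of them is a line. Such geodesics exist in every free Carnot group of rank at least two and sufficiently large step.

## 1. Introduction

### 1.1. Known results

A *geodesic* in a sub-Riemannian manifold is a length-minimizing horizontal curve parametrized by arclength. Geodesics are Lipschitz, and normal geodesics are smooth. Montgomery [Mo1] found geodesics that are not normal, and their regularity has since been a central problem of the subject [Mo2, Problem 10.1].

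In the positive direction, geodesics have no corners (Hakavuori–Le Donne [HL1], after Leonardi–Monti [LM]). At each point at least one blow-up is a line (Monti–Pigati–Vittone [MPV]), and all sufficiently iterated blow-ups are lines [HL2]. Geodesics are $C^1$ in rank two and step at most four [BCJPS], in analytic three-dimensional structures [BFPR], and in rank-two metabelian structures [LPS].

In the negative direction, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [C+] found a geodesic that is $C^2$ but not $C^3$ at an endpoint. Rossi, Schiavoni Piazza and Socionovo [RSS] obtained such a singularity at an interior point. The lowest regularity known so far is due to Cavallucci, Le Donne and Nicolussi Golo [CLN]. They construct a geodesic that is $C^{1,1/2}$ and no better, and announce Carnot examples with arbitrarily small positive Hölder exponent. All these examples are $C^1$, and both [RSS] and [CLN] record $C^1$ regularity as open.

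Our starting point is the work of Le Donne and Züst [LZ] on the free Carnot groups $G^k(\mathbb R^n)$ of rank $n$ and step $k$. Using the Hambly–Lyons theorem [HaL], they show that the inverse limit of these groups is a metric tree. They deduce that every path in $\mathbb R^n$ is a uniform limit of projections of Carnot geodesics, and present this as evidence that geodesics become more complicated as the step grows. Approximation cannot decide regularity: a corner lifts to a geodesic of the inverse limit, but not to a geodesic of any $G^k$. We find a non-differentiable path that becomes exactly minimizing at a finite step.

### 1.2. The result

For $\theta,r>0$ put
$$f_r(x)=\theta\,\frac{r x^2}{r^2+x^2}.$$

**Theorem.** *There are $\theta>0$, an integer $k_0$, and an even Lipschitz function $f:[-1,1]\to\mathbb R$, real-analytic away from $0$, with*
$$f(0)=0,\qquad \liminf_{x\to0}\frac{f(x)}{|x|}=0,\qquad \limsup_{x\to0}\frac{f(x)}{|x|}=\frac\theta2, \tag{1}$$
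*such that the following holds for all $n\ge2$ and $k\ge k_0$. Let $\Gamma$ be a horizontal lift to $G^k(\mathbb R^n)$ of the graph $\gamma(x)=(x,f(x))\in\mathbb R^2\subset\mathbb R^n$, parametrized by arclength. Then:*

1. *$\Gamma$ is the unique geodesic between its endpoints.*
2. *At the point over $x=0$, $\Gamma$ has neither a left nor a right derivative.*
3. *The blow-ups of $\Gamma$ at that point are exactly the unit-speed lifts of the $x$-axis and of the graphs of $f_r$, $r>0$.*

Thus geodesics need not be differentiable, their blow-ups need not be unique, and their blow-ups need not be lines. In particular, the theorem of [MPV] cannot be improved from "some blow-up" to "every blow-up", and the iteration in [HL2] is necessary. We do not compute $k_0$.

### 1.3. Outline and credits

The function $f$ resembles $f_r$ at a sparse sequence of scales $r\to0$ and is nearly flat in between. It solves a differential equation whose coefficients are its own iterated integrals (Section 3).

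For a competitor, let $\rho$ be the length of the part on which it fails to advance in the $x$-direction at speed at least $1/2$. This part costs length at least $\rho/4$. We show that the competitor gains less than that.

The main new tool is a localization principle (Section 5). If the step is large, a competitor must agree with $\gamma$ to arbitrarily high order in $\rho$, iterated integrals included, at many intermediate times. Such times occur almost down to distance $\rho$ from the singular point. In the window that remains, $\gamma$ is close to the graph of a single $f_r$, and that graph is minimizing in a stable sense (Section 4).

Squared constraints, and peak estimates like Lemma 2.2, go back to Liu and Sussmann [LS] and are central in [C+, RSS, CLN]. The paper [CLN] uses competitor-dependent calibrations and announces the use of iterated primitives of a constraint. Hakavuori [Ha] encoded differential equations in Carnot groups of high step to produce abnormal curves.

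## 2. Preliminaries

### 2.1. Signatures

Let $T^k=\bigoplus_{j\le k}(\mathbb R^2)^{\otimes j}$ be the truncated tensor algebra, and let $e_1,e_2$ be the standard basis of $\mathbb R^2$. For $\lambda\neq0$, the dilation $\Delta_\lambda$ multiplies level $j$ by $\lambda^j$.

The *signature* $S_k(\eta)\in T^k$ of a Lipschitz path $\eta=(x,y)$ is the terminal value of the solution of $dg=g\otimes d\eta$ that starts at $1$. Its coordinates are the iterated integrals of $\eta$. We use three standard facts; see [FV, Chapter 7] and [LZ, Section 4].

* The signature of a concatenation is the product of the signatures (Chen's identity).
* A product of iterated integrals of orders $i$ and $j$ is a universal linear combination of iterated integrals of order $i+j$ (the shuffle identity).
* $G^k(\mathbb R^2)$ is the set of step-$k$ signatures. Its horizontal curves are the solutions of $dg=g\otimes d\eta$, and the length of such a curve is the Euclidean length of $\eta$.

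So the lift of $\gamma$ is minimizing in $G^k(\mathbb R^2)$ exactly when $\gamma$ is shortest among plane paths with the same step-$k$ signature.

An *expression* is obtained from constants, $x$ and $y$ by finitely many sums, products and integrations $P\mapsto\int P\,dx$, $P\mapsto\int P\,dy$, where integrals start at the initial time. An expression defines a Lipschitz function of time along every Lipschitz path. By the shuffle identity, its value at time $t$ is a finite linear combination of iterated integrals up to time $t$, with coefficients polynomial in the initial point.

### 2.2. Three inequalities

Let $\eta=(x,y):[0,\ell]\to\mathbb R^2$ have unit speed, and put
$$Z=\{t:\dot x(t)<1/2\}.$$
Almost everywhere $1\le2\dot x+3\cdot\mathbf 1_Z$. Hence for $t\le t'$,
$$t'-t\le 2\big(x(t')-x(t)\big)+3\,|Z\cap[t,t']|. \tag{2}$$

For a function $h$ write
$$L_h(a,b)=\int_a^b\sqrt{1+h'^2}\,dx,\qquad s_h=\frac{h'}{\sqrt{1+h'^2}}.$$

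**Lemma 2.1 (calibration).** *If $h$ is $C^1$ with $|h'|\le1/4$ on the range of $x$, then*
$$\ell\ge L_h\big(x(0),x(\ell)\big)+\tfrac14|Z|+\int_\eta s_h(x)\,d\big(y-h(x)\big).$$

*Proof.* Let $\nu=(1,h')/\sqrt{1+h'^2}$. Then $\nu(x)\cdot\dot\eta\le1$, and $\nu(x)\cdot\dot\eta\le\frac12+\frac14$ on $Z$. Also $\nu\cdot d\eta=\sqrt{1+h'^2}\,dx+s_h\,d(y-h(x))$. Integrate. ∎

**Lemma 2.2 (peak estimate).** *Let $\psi:[0,\ell]\to\mathbb R$ be $K$-Lipschitz, and let $J\subset[0,\ell]$ be measurable. Then*
$$\|\psi\|_\infty\le2|\psi(0)|+48K|Z\cap J|+4K^{1/3}\Big(\Big|\int_\eta\psi^2dx\Big|+\int_{[0,\ell]\setminus J}\psi^2dt\Big)^{1/3}.$$

*Proof.* Let $M=\|\psi\|_\infty$, and let $A$ be the quantity in the last parentheses. We may assume $M>2|\psi(0)|$. Then $|\psi|\ge M/2$ on an interval of length $M/(2K)$ ending at a maximum point. Therefore
$$\frac{M^3}{8K}\le\int\psi^2dt\le2\int_\eta\psi^2dx+3\int_Z\psi^2dt\le3A+3M^2|Z\cap J|.$$
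So either $M\le48K|Z\cap J|$ or $M^3\le48KA$. ∎

## 3. The curve

We perturb the equation $w''=w-2w^3$, which has the homoclinic solution $\operatorname{sech}\tau$. Put $u(\tau)=e^{\tau/8}$.

**Lemma 3.1.** *The equation*
$$w''=w-2w^3+u \tag{3}$$
*has a solution on $(-\infty,1]$ such that*
$$0<w\le2,\qquad |w'|\le3,\qquad |w'^2-w^2+w^4|\le6u, \tag{4}$$
*and $\max_{[-2T,-T]}w\ge1/2$ for all large $T$.*

*Proof.* For a solution of (3), the quantity $E=w'^2-w^2+w^4-2uw$ satisfies $E'=-uw/4$.

Let $w_n$ be the solution with $w_n(-n)=1$ and $w_n'(-n)=0$, so that $E(-n)=-2u(-n)<0$. At a first zero of $w_n$ after $-n$ we would have both $E<0$ and $E=w_n'^2\ge0$. Thus $w_n>0$ and $E<0$ for $\tau\ge-n$.

Since $u<2$ for $\tau\le1$, the inequality $E<0$ gives $w_n<2$ and $|w_n'|<3$. In particular $w_n$ exists on $[-n,1]$. Integrating $E'$ gives $E\ge-6u$. A subsequence converges in $C^2_{\rm loc}$ to a solution $w$ on $(-\infty,1]$ with $0\le w\le2$, $|w'|\le3$ and $-6u\le E\le0$. This implies the last bound in (4).

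Suppose $w<1/2$ on $[-2T,-T]$. There $w''\ge w/2+e^{-T/4}$. So on $[0,T/2]$ the function
$$P(s)=w(-\tfrac32T+s)+w(-\tfrac32T-s)+4e^{-T/4}$$
satisfies $P''\ge P/2$, with $P'(0)=0$ and $P(0)\ge4e^{-T/4}$. Hence
$$P(T/2)\ge4e^{-T/4}\cosh\big(T/(2\sqrt2)\big).$$
This is impossible for large $T$, because $P\le5$ and $1/(2\sqrt2)>1/4$.

In particular $w$ does not vanish identically on any half-line $(-\infty,\tau]$. Since $E\le0$ and $E'=-uw/4$, it follows that $E<0$ everywhere. Hence $w>0$. ∎

Let $\theta\le1/64$ be the absolute constant fixed in Proposition 4.1 below. Define
$$f(x)=\tfrac\theta2\,|x|\,w(\log|x|)\quad(0<|x|\le2),\qquad f(0)=0,\qquad \gamma(x)=(x,f(x)).$$
The curve in the theorem is the restriction to $[-1,1]$. The function $f$ is analytic away from $0$, and $|f'|=\frac\theta2|w+w'|\le\frac14$. All derivatives of $w$ are bounded by (3), so
$$|s_f^{(j)}(x)|\le C_j|x|^{-j}. \tag{5}$$
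Note also that
$$f_r(x)=\tfrac\theta2\,|x|\operatorname{sech}(\log|x|-\log r).$$

**Lemma 3.2 (blow-ups).** *The limits of $x\mapsto f(\lambda x)/\lambda$ along sequences $\lambda\downarrow0$ are exactly $0$ and the functions $f_r$. Along such sequences the derivatives converge boundedly, and locally uniformly off $0$. In particular (1) holds.*

*Proof.* We have $f(\lambda x)/\lambda=\frac\theta2|x|\,w(\log|x|+\log\lambda)$. The translates $w(\cdot+\log\lambda)$ are precompact in $C^2_{\rm loc}$ as $\lambda\downarrow0$. By (3) and (4), each limit is a nonnegative solution of $w''=w-2w^3$ with $w'^2=w^2-w^4$. So it is $0$ or a translate of $\operatorname{sech}$.

By the last assertion of Lemma 3.1, some limit is nonzero. The set of limits is closed and invariant under translation. It therefore contains all translates of $\operatorname{sech}$, and also $0$. ∎

We need an approximation with a power rate at every scale.

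**Lemma 3.3.** *Let $\alpha=1/400$. For every $R\in(0,1]$ there is $r>0$ such that*
$$\int_{-R}^R|f'-f_r'|\,dx\le CR^{1+\alpha},$$
*with $C$ independent of $R$.*

*Proof.* Let $\tau_0=\log R$. Choose $r$ so that $\bar w=\operatorname{sech}(\cdot-\log r)$ satisfies
$$\bar w(\tau_0)=\min\{w(\tau_0),1\},\qquad \bar w'(\tau_0)\,w'(\tau_0)\ge0.$$
At $\tau_0$, (4) gives $|w-\bar w|\le Cu$ and $|w'^2-\bar w'^2|\le Cu$. Hence $|w-\bar w|+|w'-\bar w'|\le CR^{1/16}$ there.

The map $w\mapsto w-2w^3$ is $24$-Lipschitz on $[0,2]$, and $\int_{-\infty}^{\tau_0}u=8R^{1/8}$. Gronwall's inequality gives
$$|w-\bar w|+|w'-\bar w'|\le CR^{1/16}e^{24(\tau_0-\tau)}\qquad(\tau\le\tau_0).$$
Thus $|f'-f_r'|\le CR^{1/16-24\alpha}=CR^\alpha$ for $R^{1+\alpha}\le|x|\le R$. For $|x|\le R^{1+\alpha}$, use that $f'$ and $f_r'$ are uniformly bounded. ∎

Next we express (3) through the signature. Fix $m\ge5$. For $|x|\le2$, let $g(x)\in T^m$ be the signature of the graph traversed from the origin to $\gamma(x)$. Then $dg=g\otimes d\gamma$. For $x\ne0$ put
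$$V(x)=\Delta_{1/x}\,g(x).$$
Level $j$ of $g(x)$ is $O(|x|^j)$, so $V$ is bounded.

**Lemma 3.4.** *There is a linear functional $\Lambda$, involving only levels at most $5$, such that $f'(x)=\Lambda(V(x))$ for $0<|x|\le2$.*

*Proof.* Put $Y=2f/\theta$, $v=Y/x$, $D=x\,\frac d{dx}$ and $U=\operatorname{sgn}(x)|x|^{1/8}$. On both sides of $0$,
$$D^2v=v-2v^3+U,\qquad DU=U/8.$$
For $j=4,5$ define the bounded function
$$v_j=Dv-jv-\frac{U}{j+1/8}.$$
Then $(D+j)v_j=(1-j^2)v-2v^3$. Multiplying by $x^{j-1}$ and integrating gives
$$x^jv_j(x)=\int_0^x\Big((1-j^2)\,\xi^{j-2}Y(\xi)-2\,\xi^{j-4}Y(\xi)^3\Big)d\xi.$$
The integrand is a homogeneous polynomial of degree $j-1$ in the coordinates of $\gamma(\xi)$. By the shuffle identity, the integral is a linear function of level $j$ of $g(x)$. So $v_4$ and $v_5$ are linear functions of $V(x)$, and so is $v$.

Finally $41v_5-33v_4=8Dv-73v$. Therefore
$$f'=\tfrac\theta2(v+Dv)=\tfrac\theta{16}\,(81v-33v_4+41v_5).\qquad∎$$

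## 4. Stable minimality of the model curve

The graph of $f_1$ exceeds the $x$-axis in length by
$$\mathcal E=\int_{\mathbb R}\Big(\sqrt{1+f_1'^2}-1\Big)dx\le\tfrac12\int_{\mathbb R}f_1'^2\,dx\le\theta^2.$$
The excess of the graph of $f_r$ is $r\mathcal E$. We show that finitely many approximate integral identities force a path to pay this excess.

Let $\eta=(x,y):[0,\ell]\to\mathbb R^2$ have unit speed, with $x(0)=a$ and $x(\ell)=b$. Define along $\eta$
$$q=1-\frac y\theta,\qquad p=\frac a{1+a^2}+\int_0^t(2q^2-q)\,dx,$$
$$B_1=p^2+q^2-q,\qquad B_2=q-q(0)+2\int_0^tpq\,dx.$$
If $\eta$ runs along the graph of $f_1$, then $p+iq=1/(x-i)$ and $B_1=B_2=0$. Over the whole graph,
$$\int q^2dx=\int p^2dx=\frac\pi2,\qquad\int q^2(2q-1)\,dx=\frac\pi4. \tag{6}$$

**Proposition 4.1.** *The following holds if $\theta$ is a sufficiently small absolute constant. Let $0<\kappa\le\theta^{3/2}$. Suppose that $|Z|\le\kappa$, that $|a|\ge1/\kappa$, and that*
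$$\begin{gathered}|q(0)|,\ |q(\ell)|\le\kappa,\qquad\Big|\int_\eta B_1^2dx\Big|,\ \Big|\int_\eta B_2^2dx\Big|\le\kappa^3,\\ \Big|\int_\eta q^2dx\Big|,\ \Big|\int_\eta p^2dx\Big|\le2,\qquad\int_\eta q^2(2q-1)\,dx\ge\tfrac12.\end{gathered} \tag{7}$$
*Then*
$$\ell\ge b-a+\mathcal E+\tfrac14|Z|-\tfrac18\kappa.$$

*Proof.* All constants in this proof are absolute. Put $\beta=\theta^{-4/3}\kappa$, so that $\kappa\le\beta\le\theta^{1/6}$.

*Step 1: $B_1$ and $B_2$ are small.* We apply Lemma 2.2 repeatedly with $J=[0,\ell]$.

The function $q$ is $\theta^{-1}$-Lipschitz, so $\|q\|_\infty\le C\theta^{-1/3}$. Hence $p$ is $C\theta^{-2/3}$-Lipschitz. Since $|p(0)|\le\kappa$, we get $\|p\|_\infty\le C\theta^{-1/3}$. Consequently $B_1$ and $B_2$ are $C\theta^{-4/3}$-Lipschitz. As $|B_1(0)|\le3\kappa$ and $B_2(0)=0$, we obtain
$$\|B_1\|_\infty+\|B_2\|_\infty\le C\beta.$$
Since $p^2+(q-\frac12)^2=\frac14+B_1$, the function $\zeta=p+iq$ satisfies $|\zeta|\le2$ for small $\theta$.

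*Step 2: choice of a translate.* If $q<1/2$ everywhere, then $q^2(2q-1)\dot x\le0$ off $Z$. This gives $\int q^2(2q-1)dx\le C\kappa$, contrary to (7). So $q(t_*)=1/2$ for some $t_*$, and then $p(t_*)=\pm\frac12+O(\beta)$.

Choose $c$ with $x(t_*)-c=\pm1$, using the same sign, and put
$$\zeta_c=\frac1{x-c-i},\qquad q_c=\operatorname{Im}\zeta_c=\frac1{1+(x-c)^2}.$$
Then $|\zeta-\zeta_c|\le C\beta$ at time $t_*$. Write $\langle t\rangle=1+|t-t_*|$. By (2),
$$C^{-1}\langle t\rangle\le|x(t)-c-i|\le C\langle t\rangle. \tag{8}$$

*Step 3: the path stays near the translate.* The definitions give
$$d\zeta=(-\zeta^2+B_1)\,dx+i\,dB_2,\qquad d\zeta_c=-\zeta_c^2\,dx.$$
Thus $z=\zeta-\zeta_c-iB_2$ satisfies
$$d\big[(x-c-i)^2z\big]=(x-c-i)^2\big(B_1-2i\zeta_cB_2-(z+iB_2)^2\big)dx.$$
Integrate from $t_*$ and use (8). If $|z|^2\le\beta$ between $t_*$ and $t$, the result is
$$|z(t)|\le C_1\beta\langle t\rangle.$$
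For small $\theta$ we have $|z(t_*)|^2<\beta$. By continuity, the displayed bound therefore holds whenever $\langle t\rangle\le\beta^{-1/2}/(2C_1)$. At all other times $|z|\le4\le C\beta\langle t\rangle^2$. Taking imaginary parts and using (8), we obtain on all of $[0,\ell]$
$$|q-q_c|\le C\beta/q_c. \tag{9}$$

At the two endpoints $|q|\le\kappa$, so (9) gives $q_c^2\le C\beta$ there. For small $\theta$ this forces $|a-c|>3$ and $|b-c|>3$. On the other hand, (2) gives $a\le c+3$ and $b\ge c-3$. Hence $a<c<b$, and
$$q_c(x)^2\le C\beta\qquad\text{for }x\notin(a,b). \tag{10}$$

*Step 4: length.* Apply Lemma 2.1 with $h(x)=f_1(x-c)=\theta(1-q_c)$. We have
$$|s_h|\le|h'|\le2\theta q_c^{3/2},\qquad|s_h'|\le|h''|\le C\theta q_c^2,$$
and (9) says that $|y-h(x)|\le C\theta\beta/q_c$. Integration by parts and (8) give
$$\Big|\int_\eta s_h\,d(y-h(x))\Big|\le C\theta^2\beta\Big(1+\int_0^\ell q_c\,dt\Big)\le C\theta^2\beta.$$
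By (10),
$$L_h(a,b)\ge b-a+\mathcal E-\tfrac12\int_{\mathbb R\setminus[a,b]}h'^2dx\ge b-a+\mathcal E-C\theta^2\beta.$$
The total error is $C\theta^2\beta=C\theta^{2/3}\kappa$, which is at most $\kappa/8$ for small $\theta$. ∎

From now on $\theta\le1/64$ is fixed so that Proposition 4.1 holds. Constants may depend on it.

## 5. Localization

Let $L=L_f(-1,1)<3$. In this section and the next we assume, for a contradiction:

> **(H)** For every $k$ there is a unit-speed path $\eta_k:[0,\ell_k]\to\mathbb R^2$ starting at $\gamma(-1)$, with $S_k(\eta_k)=S_k(\gamma|_{[-1,1]})$ and $\ell_k\le L$, that is not the arclength parametrization of $\gamma|_{[-1,1]}$.

These paths stay in $|x|\le2$. Let $Z_k$ be the set $Z$ of $\eta_k$, and put $\rho_k=|Z_k|$. We usually drop the index $k$. All asymptotic notation refers to $k\to\infty$.

### 5.1. Constraints on the competitors

Let $\mathcal I$ be the set of expressions that vanish identically along $\gamma|_{[-1,1]}$. It is an ideal, and it is closed under the operation $IP=\int P\,dx$. Evaluated along $\eta_k$, each fixed $P\in\mathcal I$ has a Lipschitz constant bounded independently of $k$. Moreover
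$$P(0)=0,\qquad\text{and}\qquad P(\ell_k)=0\ \text{ for all large }k. \tag{11}$$

For fixed $m\ge5$ put
$$g^\eta(t)=g(-1)\otimes S_m(\eta|_{[0,t]}).$$
Its coordinates are expressions. We have $g^\eta(0)=g(-1)$, and $g^\eta(\ell)=g(1)$ for $k\ge m$. Where $x\ne0$, put
$$V^\eta=\Delta_{1/x}\,g^\eta,\qquad\omega=dy-\Lambda(V^\eta)\,dx.$$
Let $\mathcal N$ multiply level $j$ by $j$, and define a polynomial vector field on $T^m$ by
$$W(v)=v\otimes\big(e_1+\Lambda(v)e_2\big)-\mathcal Nv.$$
Differentiation gives
$$dV^\eta=\frac{V^\eta\otimes d\eta-\mathcal NV^\eta\,dx}{x}=W(V^\eta)\frac{dx}x+(V^\eta\otimes e_2)\frac\omega x. \tag{12}$$

Along $\gamma$ we have $\omega=0$ by Lemma 3.4, so $x\,V'(x)=W(V(x))$. The form $x^5\omega$ has coefficients polynomial in $(x,g^\eta)$. Hence
$$\int M(x,g^\eta)\,x^5\omega\ \in\ \mathcal I\qquad\text{for every polynomial }M. \tag{13}$$

**Lemma 5.1.** *We have $\rho_k>0$ for large $k$, and $\rho_k\to0$.*

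*Proof.* Let $B=\int x^5\omega$. By (11), $\int_\eta B^2dx=0$ for large $k$. If also $\rho=0$, then $\dot x\ge1/2$ almost everywhere. So $\eta$ is a graph and $B\equiv0$. By (12), $V^\eta$ and $V$ then solve the same differential equation on each side of $0$, with the same values at $x=\pm1$. Thus $\eta$ parametrizes $\gamma|_{[-1,1]}$, contrary to (H).

Given a small $d>0$, choose a continuous unit vector field $\nu(x)$ with $\nu_1>0$ and $|\nu_2|\le1/4$ that is tangent to $\gamma$ for $|x|\ge d$. Integrals of polynomial forms over $\eta_k$ and over $\gamma|_{[-1,1]}$ agree for large $k$. By Weierstrass approximation,
$$\int_{\eta_k}\nu\cdot d\eta_k\longrightarrow\int_{-1}^1\nu\cdot\gamma'\,dx\ge L-5d.$$
The left side is at most $L-\rho_k/4$, as in Lemma 2.1. So $\limsup\rho_k\le20d$. ∎

Call a quantity *negligible*, written $O(\rho^\infty)$, if it is $O(\rho^N)$ for every $N$. A negligible quantity stays negligible when multiplied by a fixed negative power of $\rho$. Fix
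$$\varepsilon=10^{-5},\qquad\delta=\rho^\varepsilon.$$
A time $t\in[0,\ell]$ is *good* if
$$|Z\cap[t-\lambda,t+\lambda]|\le\delta\lambda\qquad\text{for all }\lambda>0.$$
By the Hardy–Littlewood maximal inequality, the other times have measure at most $C\rho/\delta$. So every subinterval of $[0,\ell]$ of length
$$\sigma=2C\rho^{1-\varepsilon}$$
contains a good time. Let $\mathcal T$ consist of the good times together with $0$ and $\ell$.

### 5.2. The constraints hold at good times

**Proposition 5.2.** *For every $P\in\mathcal I$, the quantity $\sup_{t\in\mathcal T}|P(t)|$ is negligible.*

*Proof.* The endpoints are covered by (11). Let $t_0$ be good. All estimates below are uniform in $t_0$. Put
$$\lambda_j=\delta^{j/3},\qquad\mu_j=\delta^{2/3}\lambda_j,\qquad\varphi_0=1,\qquad\varphi_j(x)=\operatorname{sech}\frac{x-x(t_0)}{\lambda_j}\quad(j\ge1).$$
We prove by induction on $j\ge0$ that the following two statements hold for every $P\in\mathcal I$:
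$$\int_\eta\varphi_j^2P\,dx=O(\rho^\infty), \tag{$A_j$}$$
$$\|\varphi_jP\|_\infty\le\mu_j\|\varphi_j\dot P\|_\infty+O(\rho^\infty). \tag{$B_j$}$$
This suffices, because $(B_j)$ gives $|P(t_0)|=O(\mu_j)$, and $j$ is arbitrary.

Statement $(A_0)$ is (11) applied to $IP$.

*$(A_j)$ implies $(B_j)$.* Let $\psi=\varphi_jP$ and
$$J=\{t\in[0,\ell]:|t-t_0|\le\delta^{-1/4}\lambda_j\}.$$
Since $t_0$ is good, $|Z\cap J|\le\delta^{3/4}\lambda_j$. Goodness and (2) also give $|x(t)-x(t_0)|\ge|t-t_0|/4$ for large $k$. So for $j\ge1$ we have $\varphi_j\le2\exp(-\delta^{-1/4}/4)$ off $J$, which is negligible. For $j=0$ we have $J=[0,\ell]$ for large $k$.

By $(A_j)$ applied to $P^2$, the integral $\int\psi^2dx$ is negligible. Since $|\varphi_j'|\le\varphi_j/\lambda_j$, the function $\psi$ is Lipschitz with constant
$$K=\|\varphi_j\dot P\|_\infty+\|\psi\|_\infty/\lambda_j=O(1/\lambda_j).$$
Lemma 2.2 now gives
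$$\|\psi\|_\infty\le48\,\delta^{3/4}\big(\lambda_j\|\varphi_j\dot P\|_\infty+\|\psi\|_\infty\big)+O(\rho^\infty).$$
For large $k$ the term $\|\psi\|_\infty$ on the right can be absorbed, and $96\delta^{3/4}\le\delta^{2/3}$. This proves $(B_j)$.

*$(B_j)$ implies $(A_{j+1})$.* Fix $N$. Since $|\frac d{dt}IP|\le|P|$, applying $(B_j)$ to $IP,\dots,I^NP$ gives
$$\|\varphi_jI^NP\|_\infty=O(\mu_j^N).$$
Every derivative of $\operatorname{sech}^2$ is bounded by a constant times $\operatorname{sech}^2$, and $\varphi_{j+1}^2\le\varphi_j$. Thus
$$|(\varphi_{j+1}^2)^{(N)}|\le C_N\lambda_{j+1}^{-N}\varphi_j.$$
Integrate by parts $N$ times. By (11) there are no boundary terms for large $k$, so
$$\Big|\int_\eta\varphi_{j+1}^2P\,dx\Big|=\Big|\int_\eta(\varphi_{j+1}^2)^{(N)}\,I^NP\,dx\Big|=O\big((\mu_j/\lambda_{j+1})^N\big)=O(\delta^{N/3}).$$
As $N$ is arbitrary, $(A_{j+1})$ follows. ∎

### 5.3. The competitor agrees with $\gamma$ at good times

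Put $R_0=\rho^{1-2\varepsilon}$, so that $\sigma/R_0=O(\delta)$.

**Proposition 5.3.** *Fix $m\ge5$. The following estimates hold uniformly over $t\in\mathcal T$ with $|x(t)|\ge R_0$:*
$$g^\eta(t)=g(x(t))+O(\rho^\infty), \tag{14}$$
$$\begin{aligned}t&\ge L_f(-1,x(t))+\tfrac14|Z\cap[0,t]|-O(\rho^\infty)&&\text{if }x(t)<0,\\ \ell-t&\ge L_f(x(t),1)+\tfrac14|Z\cap[t,\ell]|-O(\rho^\infty)&&\text{if }x(t)>0.\end{aligned} \tag{15}$$

*Proof.* We treat $x(t)\le-R_0$. The other case is the same argument, run backwards from time $\ell$.

By (2), $x\le-R_0/2$ on $[0,t]$ for large $k$. Choose times
$$0=t_0<t_1<\dots<t_n=t$$
in $\mathcal T$, with $t_{i+1}-t_i\le3\sigma$ and $n=O(1/\rho)$. Write $\tau=\log|x|$, $x_i=x(t_i)$ and $\tau_i=\log|x_i|$.

Let $\mathcal V=\{V(x):0<|x|\le2\}$, which is a bounded set. Choose a smooth compactly supported vector field equal to $W$ on the $2$-neighbourhood of $\mathcal V$, and let $\Phi_s$ be its flow. Each $\Phi_s$ is $e^{K|s|}$-Lipschitz, for a fixed $K$.

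*Step 1: one interval.* We claim that if $V^\eta(t_i)$ is within distance $1$ of $\mathcal V$, then, uniformly in $i$ and $t$,
$$V^\eta(t_{i+1})=\Phi_{\tau_{i+1}-\tau_i}\big(V^\eta(t_i)\big)+O(\rho^\infty). \tag{16}$$

By (12), $|\dot V^\eta|\le C|V^\eta|/R_0$. So $V^\eta$ and $\tau$ vary by $O(\delta)$ on $[t_i,t_{i+1}]$, and $V^\eta$ stays in the region where the chosen field equals $W$. On this interval put
$$\Psi=\Phi_{\tau_{i+1}-\tau}(V^\eta).$$
The claim says that the increment of $\Psi$ is negligible.

When we differentiate $\Psi$ using (12), the terms containing $W$ cancel. What remains is
$$d\Psi=D\Phi_{\tau_{i+1}-\tau}(V^\eta)[V^\eta\otimes e_2]\,\frac\omega x=x_{i+1}^{-6}\,A\Big(\frac x{x_{i+1}},\,\Delta_{1/x_{i+1}}g^\eta\Big)\,x^5\omega.$$
Here $A$ is the fixed smooth function on $(0,\infty)\times T^m$ given by
$$A(\xi,v)=\xi^{-6}\,D\Phi_{-\log\xi}(\Delta_{1/\xi}v)\big[(\Delta_{1/\xi}v)\otimes e_2\big].$$
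The arguments of $A$ stay in a fixed compact convex subset of its domain, and they vary by $O(\delta)$ on the interval.

Fix $N$, and replace $A$ by its Taylor polynomial of degree $N-1$ at the value of its arguments at time $t_i$. This changes the increment of $\Psi$ by $O(\delta^N)$, because
$$|x_{i+1}|^{-6}\int_{t_i}^{t_{i+1}}|x^5\omega|=O(\sigma/R_0).$$
After the replacement, the increment is a linear combination of integrals
$$\int_{t_i}^{t_{i+1}}M(x,g^\eta)\,x^5\omega.$$
The monomials $M$ range over a fixed finite set, and the coefficients are $O(R_0^{-mN-6})$. Since $t_i,t_{i+1}\in\mathcal T$, these integrals are negligible by (13) and Proposition 5.2. So the increment of $\Psi$ is $O(\delta^N)$ for every $N$. This proves (16).

*Step 2: proof of (14).* We have $V^\eta(0)=V(-1)$, and hence $V(x_j)=\Phi_{\tau_j-\tau_0}(V^\eta(0))$. Therefore
$$V^\eta(t_j)-V(x_j)=\sum_{i<j}\Big(\Phi_{\tau_j-\tau_{i+1}}\big(V^\eta(t_{i+1})\big)-\Phi_{\tau_j-\tau_i}\big(V^\eta(t_i)\big)\Big).$$
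If (16) holds for all $i<j$, this sum has norm at most $n\,(4/R_0)^K$ times the uniform error in (16). That bound is negligible and independent of $j$. For large $k$ it is less than $1$, so (16) also holds for $i=j$.

By induction, $V^\eta(t_j)-V(x_j)$ is negligible uniformly in $j$. Applying $\Delta_{x_j}$ proves (14) at every $t_j$, and in particular at $t$.

*Step 3: proof of (15).* By Lemma 2.1 on $[0,t]$, it suffices to show that $\int_0^ts_f(x)\,d(y-f(x))$ is negligible.

Fix $N$. On each $[t_i,t_{i+1}]$, replace $s_f$ by its Taylor polynomial of degree $N-1$ at $x_i$. By (5), the total error is $O(\delta^N)$, and the polynomials have coefficients $O(R_0^{-N})$. For $j<N$, the quantity
$$\int_0^{t_i}x^j\,d(y-f(x))=\int_0^{t_i}x^j\,dy-\int_{-1}^{x_i}\xi^jf'(\xi)\,d\xi$$
is a fixed linear function of $g^\eta(t_i)-g(x_i)$, provided these are taken in $T^{\max(N,5)}$. Step 2 applies to every fixed truncation level, so this quantity is negligible. Summing over the $O(1/\rho)$ intervals shows that the whole integral is $O(\delta^N)$. As $N$ is arbitrary, it is negligible. ∎

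## 6. Proof of the theorem

We continue to assume (H). Put $R_1=\rho^{1-8\varepsilon}$. Lemma 3.3 provides $r=r_k$ such that
$$\int_{-2R_1}^{2R_1}|f'-f_r'|\,dx=O(R_1^{1+\alpha})=o(\rho). \tag{17}$$

Let $R$ be $R_0$ or $R_1$, as specified below. Since $\sigma=o(R)$, there are good times $t_-$ and $t_+$ such that $x_\pm=x(t_\pm)$ satisfy
$$R\le\pm x_\pm\le2R.$$
By (2), $t_-<t_+$. Put $\rho'=|Z\cap[t_-,t_+]|$. We claim that, for a suitable choice of $R$,
$$t_+-t_-\ge L_{f_r}(x_-,x_+)+\tfrac14\rho'-\tfrac18\rho-o(\rho). \tag{18}$$

Lemma 2.1 with $h=0$ gives $t_+-t_-\ge x_+-x_-+\rho'/4$. This is enough in the first two cases.

*Case 1: $r\ge\rho^{1-4\varepsilon}$.* Take $R=R_0$. Since $|f_r'(x)|\le2\theta|x|/r$,
$$L_{f_r}(x_-,x_+)-(x_+-x_-)\le CR_0^3/r^2\le C\rho^{1+2\varepsilon}.$$

*Case 2: $r\le\theta^{-3/2}\rho$.* Take $R=R_0$. Then
$$L_{f_r}(x_-,x_+)-(x_+-x_-)\le r\mathcal E\le\theta^{1/2}\rho\le\rho/8.$$

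*Case 3: $\theta^{-3/2}\rho<r<\rho^{1-4\varepsilon}$.* Take $R=R_1$. Put $\kappa=\rho/r$ and $X=R_1/r$. Then
$$\rho^{4\varepsilon}\le\kappa\le\theta^{3/2},\qquad1/\kappa\le\rho^{-4\varepsilon}\le X\le\rho^{-8\varepsilon}.$$
Let $\tilde\eta$ be the path $r^{-1}\eta|_{[t_-,t_+]}$, parametrized by arclength. Its set $Z$ has measure $\rho'/r\le\kappa$. Its first coordinate runs from $a=x_-/r\le-X$ to $b=x_+/r\ge X$. We verify (7) by comparing $\tilde\eta$ with the graph of $f_1$ over $[a,b]$.

By (14) and Chen's identity, the initial points and the step-$13$ signatures of $\eta|_{[t_-,t_+]}$ and $\gamma|_{[x_-,x_+]}$ differ negligibly. By (17), the graphs of $f$ and $f_r$ over $[x_-,x_+]$ have initial points differing by $O(R_1^{1+\alpha})$. By multilinearity, their iterated integrals of order $j$ differ by $O(R_1^{j+\alpha})$. After rescaling, $\tilde\eta$ and the graph of $f_1$ over $[a,b]$ therefore have:

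* initial heights that are bounded and differ by $O(XR_1^\alpha)$;
* iterated integrals of order $j\le13$ that are $O(X^j)$ and differ by $O(X^jR_1^\alpha)$.

Each of the seven quantities estimated in (7) is a linear combination of iterated integrals of order at most $13$. The highest order occurs in $\int B_1^2dx$. The coefficients are fixed polynomials in the initial height and in $a/(1+a^2)$. So the values of these quantities on the two paths differ by
$$O(X^{14}R_1^\alpha)=O\big(\rho^{\alpha(1-8\varepsilon)-112\varepsilon}\big)=o(\rho^{12\varepsilon})=o(\kappa^3).$$
Here we used $\alpha(1-8\varepsilon)>124\varepsilon$, which holds for $\alpha=1/400$ and $\varepsilon=10^{-5}$.

On the graph of $f_1$ over $[a,b]$ we have $B_1=B_2=0$, and $0<q\le\kappa^2$ at the endpoints. The other three integrals tend to the values in (6), because $X\to\infty$. Hence $\tilde\eta$ satisfies (7) for large $k$.

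Apply Proposition 4.1 to $\tilde\eta$ and multiply by $r$:
$$t_+-t_-\ge x_+-x_-+r\mathcal E+\tfrac14\rho'-\tfrac18\rho.$$
Since $L_{f_r}(x_-,x_+)\le x_+-x_-+r\mathcal E$, this proves (18) in the last case.

*The contradiction.* By (17), we may replace $L_{f_r}$ by $L_f$ in (18). Add the two inequalities (15), taken at $t_-$ and $t_+$. The result is
$$\ell\ge L+\tfrac14\rho-\tfrac18\rho-o(\rho).$$
By Lemma 5.1, the right side exceeds $L$ for large $k$. This contradicts (H).

*Assertion 1.* Since (H) fails, there is $k_0$ with the following property. The arclength parametrization of $\gamma|_{[-1,1]}$ is the only unit-speed path of length at most $L$ with its initial point and its step-$k_0$ signature. The same then holds for every $k\ge k_0$. This is assertion 1 for $n=2$.

For $n>2$, project a competitor of length at most $L$ orthogonally to $\mathbb R^2$. The projection has the same step-$k$ signature as $\gamma|_{[-1,1]}$, so it is a reparametrization of that curve and has length $L$. Equality of lengths forces the remaining coordinates of the competitor to be constant.

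*Assertion 2.* Suppose that $\Gamma$ had a one-sided derivative at the point over the origin. Then so would its plane projection $(x,y)$. The $x$-component of this derivative would be positive, since $|f'|\le1/4$. So $f(x)/x$ would have a one-sided limit at $0$. As $f$ is even, this contradicts (1), which was proved in Lemma 3.2.

*Assertion 3.* Let $t_*$ be the time at which $\Gamma$ lies over the origin. The blow-ups of $\Gamma$ are the locally uniform limits, along sequences $\lambda\downarrow0$, of the curves
$$t\mapsto\Delta_{1/\lambda}\big(\Gamma(t_*)^{-1}\Gamma(t_*+\lambda t)\big).$$
This curve is the unit-speed lift of the graph of $f(\lambda x)/\lambda$. The convergence in Lemma 3.2 implies convergence of the derivatives in $L^1_{\rm loc}$, and hence of arclengths and iterated integrals. So the blow-ups are exactly the unit-speed lifts of the graphs of $0$ and of the $f_r$. ∎
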